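\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{outtheorem}{Theorem}
\renewcommand{\theouttheorem}{\Alph{outtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\gg}{\mathfrak{g}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\hg}{\hat g}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\Ric}{Ric}
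\DeclareMathOperator{\ric}{ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hess}{Hess}
\numberwithin{equation}{section}

\title{Uniqueness of the singularity model of a homogeneous Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every homogeneous Ricci flow on $G/H$ with finite extinction time collapses the fibers of a fibration $K/H\to G/H\to G/K$, with $K$ compact. The metrics converge to a smooth metric on the base and, after rescaling, to an Einstein metric on the fiber, so the singularity model is unique. As an application, we determine which singularities occur on a given homogeneous space, and we prove that those with an unstable Einstein fiber arise only from a null set of initial metrics.
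\end{abstract}

\maketitle

\section{Introduction}

A family of Riemannian metrics $g(t)$ on a manifold $M$ evolves by Hamilton's Ricci flow \cite{ham} if
\begin{equation}\label{eq:RF}
\frac{\partial g(t)}{\partial t}=-2\ric(g(t)),\qquad g(0)=g_0 .
\end{equation}
When $M=G/H$ and $g_0$ is $G$-invariant, \eqref{eq:RF} is an ordinary differential equation on the space of $G$-invariant metrics, and one speaks of a \emph{homogeneous Ricci flow}. Let $[0,T)$ be the maximal interval of existence. The solution is \emph{immortal} if $T=\infty$, and has \emph{finite extinction time} if $T<\infty$.

By work of Lafuente \cite{laf}, the second case occurs exactly when the scalar curvature becomes positive. B\"ohm \cite{boe} proved that it always occurs on compact homogeneous spaces other than tori, and Araujo \cite{ara} proved it for a large family of metrics on quotients of semidirect products. B\"ohm also showed that every homogeneous singularity is of Type I. Together with \cite{nab}, \cite{emt} and \cite{pw}, this implies that the parabolic rescalings at time $T$ \emph{subconverge} to a shrinking soliton covered by a product $E\times\RR^k$, where $E$ is a compact homogeneous Einstein manifold.

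This leaves two basic questions. Does the limit depend on the subsequence? And where is $E$ inside $M$, or in other words, what is left of $(M,g(t))$ at time $T$? Answers are known in special cases, for instance in dimension three \cite{ij} and for compact spaces with two inequivalent isotropy summands \cite{buz}. The most general result we are aware of is in \cite{boe}: if $G/H$ is compact and its isotropy summands are pairwise inequivalent, then $E$ is a space $K/H$ for an intermediate subgroup $K$. That hypothesis makes all invariant metrics simultaneously diagonal, and it already fails for left-invariant metrics on Lie groups. For general Ricci flows, uniqueness of the limit has been established for compact models \cite{cmz}, for round cylinders, and for products $E\times \RR^k$ under rigidity assumptions on $E$; see \cite{cm} and \cite{fl}.

In this article we answer both questions for all homogeneous Ricci flows.

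\begin{outtheorem}\label{thm:A}
Let $G$ be a connected Lie group, $H$ a compact subgroup, and $g(t)$ a $G$-invariant Ricci flow on $M=G/H$ with finite extinction time $T$. Then there is a compact subgroup $K$ of $G$ containing $H$, such that $F=K/H$ is connected, $\dim F\geq2$, and the following hold.
\begin{enumerate}
\item As $t\to T$, $g(t)$ converges to $\pi^*g_B$, where $\pi\colon G/H\to G/K$ is the projection and $g_B$ is a $G$-invariant Riemannian metric on $G/K$.
\item As $t\to T$, $(T-t)^{-1}g(t)|_F$ converges to a $K$-invariant metric $g_E$ with $\ric(g_E)=\frac12g_E$.
\item As $\lambda\to\infty$, the flows $\lambda\, g(T+\sigma/\lambda)$, $\sigma<0$, converge in the pointed $C^\infty$ topology to the Riemannian product $(F,|\sigma|g_E)\times\RR^k$, where $k=\dim G/K$.
\end{enumerate}
\end{outtheorem}

No subsequences are taken, and no diffeomorphisms are used in (1) and (2). We do not assume that $G$ is compact or unimodular, nor that $g_E$ is isolated or integrable. Every connected homogeneous Riemannian manifold has a presentation as in the theorem. We call $(K,g_E,g_B)$ the \emph{singular data} of the flow.

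Since $g_B$ is positive definite, the flow can be restarted on $G/K$. This defines a canonical homogeneous Ricci flow through singularities (Corollary \ref{cor:through}). For example, every left-invariant Ricci flow on $\mathrm{SL}(2,\mathbb{C})$ with finite extinction time shrinks the cosets of a conjugate of $\mathrm{SU}(2)$ to round points, and continues as an expanding hyperbolic $3$-space.

The main idea comes from \cite{ara}. For an invariant metric on $(K\ltimes V)/H$ with $K/H\perp V$, where $V$ is a representation of a compact group $K$, the Ricci curvature along $K/H$ is the intrinsic one minus a term measuring how far the metric on $V$ is from being $K$-invariant. Araujo used monotone quantities built from the metric on $V$ to show that this defect is integrable in time. Hence $K/H$ follows its own Ricci flow up to an integrable error. There, the splitting of the group and the orthogonality are hypotheses. We show that both emerge at any singularity. A dichotomy in the decay rates of Killing fields produces the subgroup $K$, and rescaling contracts the Lie algebra $\gg$ to $\kk\ltimes V$, with $V=\gg/\kk$. The failure of orthogonality is a second defect. It has growing as well as decaying modes, so we replace the eigenvalue sums of \cite{ara} by an indefinite quadratic form. Once both defects are integrable, the base metric converges, and so does the fiber metric by the \L ojasiewicz inequality.

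Our second result says which singular data occur. A $K$-invariant Einstein metric on $K/H$ is \emph{unstable} if the Hessian of the scalar curvature, on the space of $K$-invariant metrics of the same volume, has a positive direction at it.

\begin{outtheorem}\label{thm:B}
Let $G$ and $H$ be as in Theorem \ref{thm:A}.
\begin{enumerate}
\item Let $K\supset H$ be a compact subgroup with $K/H$ connected and of positive dimension. Let $g_E$ be a $K$-invariant metric on $K/H$ with $\ric(g_E)=\frac12g_E$, and let $g_B$ be any $G$-invariant metric on $G/K$. Then some $G$-invariant Ricci flow on $G/H$ has singular data $(K,g_E,g_B)$.
\item The $G$-invariant initial metrics for which $T<\infty$ and $g_E$ is unstable form a set of Lebesgue measure zero.
\end{enumerate}
\end{outtheorem}

Two of our tools have been used before for the backward limits of ancient homogeneous solutions. The compactness theorem of \cite{bwz} leads to the uniqueness of such limits in the noncollapsed case in \cite{bls}, and invariant manifolds at a degenerate metric are used to construct collapsed solutions in \cite{ps}. See \cite{kp} for recent work on ancient solutions.

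The article is organized as follows. Section \ref{sec:prelim} collects the known results that we use. In Section \ref{sec:collapse} we construct the subgroup $K$. In Section \ref{sec:algebraic} we compare the Ricci curvature of $G/H$ with that of $(K\ltimes V)/H$. Section \ref{sec:main} contains the integral estimate and the proof of Theorem \ref{thm:A}, and Section \ref{sec:set} contains the proof of Theorem \ref{thm:B}.

\section{Preliminaries on homogeneous Ricci flows}\label{sec:prelim}

Let $M=G/H$ be as in Theorem \ref{thm:A}, with base point $p=eH$. We identify $X\in\gg$ with the Killing field it generates, and we write $g(X,Y)$ for $g(X(p),Y(p))$. The endomorphism $A_X\coloneqq(\nabla X)_p$ of $T_pM$ is skew-symmetric, and the bracket of $\gg$ satisfies
\begin{equation}\label{eq:bracket}
[X,Y](p)=A_XY(p)-A_YX(p).
\end{equation}

Given an $\Ad(H)$-invariant complement $\mm$ of $\hh$, invariant metrics correspond to $\Ad(H)$-invariant inner products on $\mm\cong T_pM$. By \cite[Corollary 7.38]{be}, for $X\in\mm$,
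\begin{equation}\label{eq:ricci}
\ric(g)(X,X)=-\tfrac12\mathrm{B}(X,X)-\tfrac12\sum_i|[X,X_i]_\mm|^2+\tfrac14\sum_{i,j}g([X_i,X_j]_\mm,X)^2-g([Z,X]_\mm,X).
\end{equation}
Here $\mathrm{B}$ is the Killing form, $\{X_i\}$ is an orthonormal basis of $\mm$, and $Z\in\mm$ is dual to $\tr\ad$. As in \cite{lau}, we will vary the Lie bracket $\mu$ of $\gg$, and we then denote \eqref{eq:ricci} by $\ric_\mu(g)$. It is a quadratic polynomial in $\mu$.

We need the Palais--Smale property of the scalar curvature.

\begin{theorem}[{\cite[Theorem A]{bwz}}]\label{thm:PS}
Let $F$ be a connected homogeneous space of a compact Lie group $K$. Consider a sequence of $K$-invariant metrics of volume one on $F$, whose scalar curvatures lie in a compact subset of $(0,\infty)$ and whose traceless Ricci tensors tend to zero in norm. Then a subsequence converges in the space of $K$-invariant metrics.
\end{theorem}

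\subsection{The rescaled Ricci flow}

From here until the end of Section \ref{sec:main}, $g(t)$ is a $G$-invariant Ricci flow with finite extinction time $T$. Set $\tau\coloneqq-\log(T-t)$ and $\hg(\tau)\coloneqq e^\tau g(t)$. Denoting $\frac{d}{d\tau}$ by a prime, we have
\begin{equation}\label{eq:rescaled}
\hg'=\hg-2\ric(\hg).
\end{equation}

\begin{notation}
Unless stated otherwise, norms, connections and curvatures are those of $\hg(\tau)$, and $\tau$ is large. We write $o(1)$ for a quantity that tends to zero as $\tau\to\infty$, uniformly in the vectors involved. Constants $C$ may depend on the solution but not on $\tau$.
\end{notation}

The next theorem combines the Type I estimate of \cite{boe}, the blow-up theorem of \cite{nab} and \cite[Theorem 1.1]{emt}, and the rigidity of homogeneous gradient solitons \cite[Theorem 1.1]{pw}.

\begin{theorem}\label{thm:sub}
Every sequence $\tau_i\to\infty$ has a subsequence along which $(M,\hg(\tau_i),p)$ converges in the pointed $C^\infty$ topology. The limit is a complete nonflat homogeneous manifold whose universal cover is a product $E\times\RR^k$, where $E$ is Einstein with constant $\frac12$.
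\end{theorem}

In particular, the eigenvalues of the Ricci endomorphism $\Ric$ of $T_pM$ approach $\{0,\frac12\}$. Let $\Pi=\Pi(\tau)$ be its spectral projection for the eigenvalues near $\frac12$. This projection is smooth in $\tau$, so it has constant rank $d\geq2$.

\begin{corollary}\label{cor:asymp}
The curvature of $\hg$ is bounded, and its injectivity radius is bounded away from zero. Moreover,
\[
|2\Ric-\Pi|+|\Rm((1-\Pi)\,\cdot,\cdot,\cdot,\cdot)|+|\Pi'|+|\Gamma|=o(1),
\]
where the $(1,2)$-tensor $\Gamma$ is the $\tau$-derivative of the Levi-Civita connection.
\end{corollary}

\begin{proof}
The first sentence, and the decay of the first two terms, follow from Theorem \ref{thm:sub} by passing to subsequences. All limits have parallel Ricci tensor, so in the same way $|\nabla\Ric|+|\nabla^2\Ric|=o(1)$. The first variation formula for the connection gives $|\Gamma|\leq C|\nabla\Ric|$. Under \eqref{eq:rescaled} the Ricci endomorphism satisfies
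\[
\Ric'=\Delta\Ric+2\Rm(\Ric)-\Ric,
\]
where the curvature acts on symmetric endomorphisms so that $\Rm(\mathrm{Id})=\Ric$. The right-hand side vanishes on $E\times\RR^k$. Hence $|\Ric'|=o(1)$, and the spectral gap gives $|\Pi'|\leq C|\Ric'|$.
\end{proof}

\section{The Ricci flow along the collapsing directions}\label{sec:collapse}

A priori, the image of $\Pi(\tau)$ could rotate forever. We first replace it by a fixed subspace, using a cone argument of the kind found in \cite{mz}.

\begin{lemma}\label{lem:dich}
There is an $H$-invariant subspace $\ff\subset T_pM$ of dimension $d$ with the following property. For any fixed complement $W$ of $\ff$ and all nonzero $X\in\ff$ and $U\in W$,
\begin{equation}\label{eq:rates}
(\log|X|)'=o(1),\qquad(\log|U|)'=\tfrac12+o(1),\qquad \hg(X,U)=o(1)|X||U|.
\end{equation}
Moreover, the $\hg$-orthogonal projection $P$ onto $\ff$ satisfies $|P-\Pi|=o(1)$.
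\end{lemma}

\begin{proof}
For a fixed nonzero $X\in T_pM$ let $r=r_X\coloneqq|(1-\Pi)X|^2/|X|^2\in[0,1]$. By \eqref{eq:rescaled} and Corollary \ref{cor:asymp},
\[
(|X|^2)'=(r+o(1))|X|^2,\qquad (|\Pi X|^2)'=\hg((1-2\Ric)\Pi X,X)+\hg(\Pi'X,X)=o(1)|X|^2 .
\]
Thus there is a nonincreasing function $\eta(\tau)\to0$, independent of $X$, such that
\[
|(\log|X|^2)'-r|\leq\eta,\qquad|r'-r(1-r)|\leq\eta .
\]
Fix $\tau_0$ with $\eta(\tau_0)<\frac18$. If $r(\tau_1)>\frac12$ for some $\tau_1\geq\tau_0$, then $r>\frac12$ from then on, because $r'>0$ whenever $r=\frac12$. In this case $(1-r)'\leq-\frac12(1-r)+\eta$, so $r\to1$ at a rate that depends only on $\tau_1$.

Let $\ff$ consist of $0$ and of those $X$ with $r_X\leq\frac12$ on $[\tau_0,\infty)$. For such $X$ we have $r\leq2\eta$. Indeed, if $r(\tau_1)>2\eta(\tau_1)$, then $r'\geq\frac12r(\tau_1)-\eta(\tau_1)>0$ until $r$ exceeds $\frac12$. It follows that $|X|=e^{o(\tau)}$ for $X\in\ff\setminus\{0\}$, whereas $|X|=e^{\tau/2+o(\tau)}$ for $X\notin\ff$. Hence $\ff$ is an $H$-invariant linear subspace.

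Since $\ff\cap\ker\Pi=0$, we have $\dim\ff\leq d$. Conversely, every nonzero vector in the image of $\Pi(\tau_1)$ has $r\leq\frac12$ on $[\tau_0,\tau_1]$. So any subsequential limit of these images in the Grassmannian, as $\tau_1\to\infty$, lies in $\ff$. Therefore $\dim\ff=d$, and $r\leq2\eta$ on $\ff$ gives $|P-\Pi|=o(1)$.

Finally, the open sets $\{X: r_X(\tau_1)>\frac12\}$ increase with $\tau_1$ and cover $W\setminus\{0\}$. By compactness of the sphere of $W$, one of them contains $W\setminus\{0\}$. Hence $r\to1$ uniformly on $W\setminus\{0\}$, and \eqref{eq:rates} follows.
\end{proof}

Let $\kk\coloneqq\{X\in\gg: X(p)\in\ff\}$. This is an $\Ad(H)$-invariant subspace containing $\hh$.

\begin{lemma}\label{lem:killing}
For each $X\in\kk$ we have $|A_X|\leq e^{o(\tau)}$. If $V$ is any fixed complement of $\kk$ in $\gg$, then $|A_U|=o(1)|U|$ for $U\in V$. Furthermore, $\kk$ is a subalgebra.
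\end{lemma}

\begin{proof}
For $X\in\gg$ we have $A_X'=\Gamma(\cdot,X)$. Since $A_X$ is skew-symmetric at all times, its norm is given by $|A_X|^2=-\tr A_X^2$, an expression that does not involve the metric. Therefore
\[
|A_X|(\tau)\leq|A_X|(\tau_1)+\int_{\tau_1}^\tau o(1)\,|X|(\sigma)\,d\sigma .
\]
For $X\in\kk$ the integrand is at most $e^{o(\sigma)}$, which proves the first claim. For $U\in V$, a fixed large $\tau_1$, and $\tau_1\leq\sigma\leq\tau$, \eqref{eq:rates} gives $|U|(\sigma)\leq e^{-(\tau-\sigma)/4}|U|(\tau)$. As $|A_U|(\tau_1)\leq C|U|(\tau_1)$ on $V$, the second claim follows.

If $X,Y\in\kk$, then $|[X,Y]|\leq e^{o(\tau)}$ by \eqref{eq:bracket}. Vectors outside $\ff$ grow like $e^{\tau/2+o(\tau)}$, so $[X,Y]\in\kk$.
\end{proof}

The $G$-invariant distribution determined by $\ff$ is therefore integrable. Its leaf $F$ through $p$ is the orbit of the connected subgroup with Lie algebra $\kk$, and it does not depend on $\tau$. Let $\gamma(\tau)\coloneqq\hg(\tau)|_F$.

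\begin{proposition}\label{prop:K}
The second fundamental form of $F$ satisfies $|\II|=o(1)$, and
\begin{equation}\label{eq:almostE}
\ric(\gamma)=(\tfrac12+o(1))\gamma .
\end{equation}
The stabilizer $K$ of $F$ in $G$ is a compact subgroup with Lie algebra $\kk$, it contains $H$, and $F=K/H$.
\end{proposition}

\begin{proof}
Fix $X,Y\in\kk\setminus\hh$. Then $\II(X,Y)=(1-P)A_YX$, so $w\coloneqq|\II(X,Y)|$ is the distance from $A_YX$ to the fixed subspace $\ff$. When differentiating a distance to a fixed subspace, the variation of the nearest point does not contribute. Writing $N=\II(X,Y)$, we get
\[
(w^2)'=\hg'(N,N)+2\hg(\Gamma(X,Y),N)=(1+o(1))w^2+o(1)|X||Y|\,w,
\]
because $|\Pi N|=o(1)|N|$. By \eqref{eq:rates}, the quotient $y\coloneqq w/(|X||Y|)$ satisfies
\[
y'\geq(\tfrac12-o(1))\,y-o(1)
\]
wherever it is positive, uniformly in $X$ and $Y$. So for each $\epsilon>0$ there is a time $\tau_\epsilon$, independent of $X$ and $Y$, after which $y\geq\epsilon$ implies $y'\geq y/4$. If $y$ were at least $\epsilon$ at some time after $\tau_\epsilon$, it would grow exponentially. But $y\leq|A_Y|/|Y|\leq e^{o(\tau)}$ by Lemma \ref{lem:killing}. Hence $|\II|=o(1)$.

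By Corollary \ref{cor:asymp} and $|P-\Pi|=o(1)$, the curvature of any plane spanned by a tangent and a normal vector of $F$ is $o(1)$. The Gauss equation now gives \eqref{eq:almostE}. The leaf $F$ is homogeneous, hence complete, and so it is compact by Myers' theorem. As $G$ permutes the leaves, $K=\{x\in G: xp\in F\}$. This set is compact because $H$ and $F$ are, and the remaining assertions follow.
\end{proof}

\begin{proposition}\label{prop:compact}
For large $\tau$, the metrics $\gamma(\tau)$ stay in a compact subset of the space of $K$-invariant metrics on $F$.
\end{proposition}

\begin{proof}
By the Gauss equation the curvature of $\gamma$ is bounded. A closed geodesic of $F$ is a closed curve in $M$ of geodesic curvature at most $|\II|\leq1$. Such a curve cannot be arbitrarily short. Otherwise, by the bounds on the curvature and injectivity radius of $\hg$, the squared distance in $M$ from one of its points would be strictly convex along the whole closed curve. Klingenberg's lemma then bounds the injectivity radius of $\gamma$ from below, and with it $\vol(\gamma)$. The volume is bounded from above by \eqref{eq:almostE} and Bishop's theorem. Hence Theorem \ref{thm:PS} applies to the volume one rescalings of $\gamma(\tau_i)$, for every sequence $\tau_i\to\infty$.
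\end{proof}

\section{Algebraic bounds for the Ricci curvature}\label{sec:algebraic}

\begin{notation}\label{not:blocks}
Choose an $\Ad(K)$-invariant complement $V$ of $\kk$ in $\gg$, and let $\theta$ be the representation of $K$ on $V$. Identify $\ff$ with an $\Ad(H)$-invariant complement of $\hh$ in $\kk$, and take $\mm=\ff\oplus V$. We decompose
\[
\hg|_{\ff\times\ff}=\gamma,\qquad\hg|_{\ff\times V}=\alpha,\qquad\hg|_{V\times V}=c+a,
\]
where $c$ is the average of $\hg|_{V\times V}$ over $\theta(K)$, so that $a$ has average zero. We call $x\coloneqq(\alpha,a)$ the \emph{defect}, and we set $|x|^2\coloneqq|\alpha|^2+|a|^2$, with norms taken with respect to $\gamma\oplus c$.
\end{notation}

\begin{lemma}\label{lem:small}
The defect satisfies $|x|=o(1)$.
\end{lemma}

\begin{proof}
For $X\in\kk$ and $U\in V$, equation \eqref{eq:bracket}, the skew-symmetry of $A_X$ and Lemma \ref{lem:killing} give
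\[
\hg([X,U],U)=-\hg(A_UX,U)=o(1)|X||U|^2 .
\]
As $F$ is connected, every element of $K$ has the form $\exp(X)h$, with $h\in H$ and $X$ in a fixed bounded subset of $\kk$. On that subset $|X|\leq C$, by Proposition \ref{prop:compact}. Integrating the estimate along $\theta(\exp(sX))\theta(h)U$ for $s\in[0,1]$, we obtain $|\theta(k)U|^2=(1+o(1))|U|^2$ uniformly in $k\in K$. Thus $|a|=o(1)$, and then $|\alpha|=o(1)$ by \eqref{eq:rates}.
\end{proof}

In particular, the norms of $\hg$ and of $\gamma\oplus c$ are uniformly equivalent. Let $\mu$ be the bracket of $\gg$. Let $\mu_0$ be the bracket that agrees with $\mu$ on $\kk\times\gg$ and vanishes on $V\times V$. It is the bracket of $K\ltimes_\theta V$.

\begin{lemma}\label{lem:contract}
We have $|\ric_\mu(\hg)-\ric_{\mu_0}(\hg)|\leq Ce^{-\tau/3}$.
\end{lemma}

\begin{proof}
Extend $\hg$ to $\gg$ by a fixed inner product on $\hh$, with $\hh\perp\mm$. On $\kk$ this inner product is uniformly equivalent to a fixed one, by Proposition \ref{prop:compact}. For $X\in\kk$ the operator $\theta(X)$ is skew-symmetric for $c$, so its squared $c$-norm $-\tr\theta(X)^2$ does not depend on $\tau$. Hence $|\mu_0|\leq C$.

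The difference $\mu-\mu_0$ has both of its arguments in $V$, where lengths grow uniformly like $e^{\tau/2+o(\tau)}$. Its $V$-component thus has norm at most $e^{-\tau/2+o(\tau)}$, and its $\kk$-component has norm at most $e^{-\tau+o(\tau)}$. The lemma follows because \eqref{eq:ricci} is quadratic in the structure constants of an orthonormal basis.
\end{proof}

We identify $(K\ltimes V)/H$ with $F\times V$. Here $V$ acts by translations and $K$ acts diagonally. The tensors $\alpha$ and $a$ extend to a $K$-equivariant $V^*$-valued $1$-form on $F$ and to a $K$-equivariant function $F\to\Sym^2V^*$ of mean zero. We denote these by the same letters. Below, $d$, $\delta$, $\nabla$ and $\Delta=-\delta d$ are the operators of $(F,\gamma)$, acting componentwise. They preserve equivariance. Inner products of equivariant tensors are constant on $F$, so $L^2$ identities and inequalities for them hold at the point $p$.

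\begin{proposition}\label{prop:linear}
Let $\gamma$ range over a compact set of $K$-invariant metrics on $F$, let $c$ be any $K$-invariant inner product on $V$, and let $|x|$ be small. If $q$ is the inner product on $\mm$ with blocks $\gamma$, $\alpha$ and $c+a$, then
\begin{gather*}
\ric_{\mu_0}(q)|_{\ff\times\ff}=\ric(\gamma)+O(|x|^2),\qquad
\ric_{\mu_0}(q)|_{\ff\times V}=\tfrac12\delta d\alpha+O(|x|^2),\\
\ric_{\mu_0}(q)|_{V\times V}=-\tfrac12\Delta a+O(|x|^2),
\end{gather*}
with constants independent of $c$.
\end{proposition}

\begin{proof}
Any two choices of $c$ differ by a $K$-equivariant automorphism of $V$, which extends to an automorphism of $\mu_0$. So we may fix $c$, and by Taylor's theorem it suffices to compute the linearization at $x=0$.

The metric $\gamma\oplus c$ is the Riemannian product of $(F,\gamma)$ and the flat space $(V,c)$. In orthonormal coordinates $u_j$ on $V$, the variation is
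\[
h=\sum_j(\alpha^j\otimes du_j+du_j\otimes\alpha^j)+\sum_{i,j}a^{ij}\,du_i\otimes du_j,
\]
with coefficients independent of $u$. By \cite[Theorem 1.174]{be}, the variation of the Ricci tensor is $\frac12\Delta_Lh-\delta^*\delta h-\frac12\nabla d\tr h$. The function $\tr h$ is invariant, hence constant. Since the forms $du_j$ are parallel, the Lichnerowicz Laplacian $\Delta_L$ acts on $\alpha^j$ as $d\delta+\delta d$ and on $a^{ij}$ as $-\Delta$. Finally $\delta h=\sum_j(\delta\alpha^j)\,du_j$, so $\delta^*\delta h$ has only a mixed block, equal to $\frac12d\delta\alpha$. Adding these terms gives the result.
\end{proof}

\begin{remark}
For $\alpha=0$, exact formulas for the two diagonal blocks are given in \cite[Section 4]{ara}. Proposition \ref{prop:linear} keeps the two features of those formulas that matter here. The defect enters the fiber equation only quadratically, and the $V$-block drives $a$ to zero.
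\end{remark}

We now insert Lemma \ref{lem:contract} and Proposition \ref{prop:linear} into \eqref{eq:rescaled}, and average the $V$-block over $K$. Since $\Delta a$ has mean zero, we obtain the following system.

\begin{corollary}\label{cor:system}
With $\varepsilon\coloneqq|x|^2+e^{-\tau/3}$, and errors measured with respect to $\gamma\oplus c$,
\begin{align}
\gamma'&=\gamma-2\ric(\gamma)+O(\varepsilon),& c'&=c+O(\varepsilon),\label{eq:slow}\\
\alpha'&=\alpha-\delta d\alpha+O(\varepsilon),& a'&=a+\Delta a+O(\varepsilon).\label{eq:fast}
\end{align}
\end{corollary}

\section{The convergence of the flow at the singular time}\label{sec:main}

\subsection{On perturbed gradient flows}

On the space of $K$-invariant metrics on $F$, with the Riemannian metric $\langle h,h\rangle_\gamma=\tr(\gamma^{-1}h)^2$, consider the real analytic function
\[
\cW(\gamma)\coloneqq\scal(\gamma)+\log\vol(\gamma).
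\]
Since $F$ is compact and homogeneous, the variation of $\scal$ in the direction $h$ is $-\langle\ric(\gamma),h\rangle$. Hence
\begin{equation}\label{eq:grad}
2\nabla\cW=\gamma-2\ric(\gamma).
\end{equation}
We will use the following standard variant of \L ojasiewicz's convergence theorem.

\begin{lemma}\label{lem:loj}
If a curve $\gamma(\tau)$ stays in a compact set and $|\gamma'-2\nabla\cW|\leq Ce^{-\tau/3}$, then it converges to a critical point of $\cW$.
\end{lemma}

\begin{proof}
We have $\cW(\gamma)'\geq|\nabla\cW|^2-Ce^{-2\tau/3}$. So, for $\Lambda$ large, the bounded function $\cW(\gamma)-\Lambda e^{-2\tau/3}$ has derivative at least $\frac12\rho^2$, where $\rho\coloneqq|\nabla\cW|+e^{-\tau/3}$. Let $\cW_\infty$ be its limit. Then $\mathcal{E}\coloneqq\cW_\infty-\cW(\gamma)+\Lambda e^{-2\tau/3}$ is positive, tends to zero, and satisfies $-\mathcal{E}'\geq\frac12\rho^2$.

The $\omega$-limit set of the curve is compact, and $\cW=\cW_\infty$ on it. By the \L ojasiewicz inequality \cite{loj}, there is $\kappa\in(0,\frac12)$ such that $|\cW-\cW_\infty|^{1-\kappa}\leq C|\nabla\cW|$ in a neighborhood of this set. Thus $\mathcal{E}^{1-\kappa}\leq C\rho$ for large $\tau$, and so $\rho\leq-C(\mathcal{E}^\kappa)'$. Hence $\rho$ is integrable. Since $|\gamma'|\leq C\rho$, the curve converges, and $\nabla\cW$ vanishes at the limit.
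\end{proof}

\subsection{Dynamical estimates and the main theorem}

The next lemma takes the place of the integral curvature bounds of \cite[Section 5]{ara}.

\begin{lemma}\label{lem:integrable}
The function $|x|^2$ is integrable along the flow. In fact,
\[
|x(\tau)|^2+\int_\tau^\infty|x|^2\leq Ce^{-\tau/2}.
\]
\end{lemma}

\begin{proof}
Let $\cA\coloneqq(\ff^*\otimes V^*)^H$ be the space of equivariant $V^*$-valued $1$-forms on $F$. The subspace $\cA_1\subset\cA$ of closed forms does not depend on $\tau$. Write $\alpha=\alpha_1+\alpha_2$, with $\alpha_1\in\cA_1$ and $\alpha_2\perp\cA_1$ at time $\tau$. As $d\delta\alpha_2\in\cA_1$, we have $|\delta\alpha_2|^2=\langle\alpha_2,d\delta\alpha_2\rangle=0$.

For a coclosed $1$-form $\omega$ on $F$, Bochner's formula reads
\[
\tfrac12\int_F|d\omega|^2=\int_F|\delta^*\omega|^2+\ric(\gamma)(\omega,\omega).
\]
We apply this to the components of $\alpha_2$, and we apply Lichnerowicz's eigenvalue estimate to the components of $a$, which have mean zero. By \eqref{eq:almostE},
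\begin{equation}\label{eq:gaps}
|d\alpha|^2\geq(1-o(1))|\alpha_2|^2,\qquad|\nabla a|^2\geq(\tfrac12-o(1))|a|^2 .
\end{equation}

By \eqref{eq:slow}, \eqref{eq:almostE} and Lemma \ref{lem:small}, we have $\gamma'=o(1)\gamma$ and $c'=(1+o(1))c$. So the squared norm of a fixed element of $\cA$ has logarithmic derivative $-1+o(1)$. For a fixed element of $\Sym^2V^*$ it is $-2+o(1)$. Note also that $|\alpha_2|$ is the distance from $\alpha$ to the fixed subspace $\cA_1$. Let $\mathcal{R}$ stand for any term of the form $o(1)|x|^2+O(e^{-\tau/3}|x|)$. Then \eqref{eq:fast} gives
\[
(|\alpha|^2)'=|\alpha|^2-2|d\alpha|^2+\mathcal{R},\qquad
(|\alpha_2|^2)'=|\alpha_2|^2-2|d\alpha|^2+\mathcal{R},\qquad
(|a|^2)'=-2|\nabla a|^2+\mathcal{R}.
\]
Together with \eqref{eq:gaps}, this yields
\[
(|\alpha_1|^2)'=|\alpha_1|^2+\mathcal{R},\qquad(|\alpha_2|^2)'\leq-|\alpha_2|^2+\mathcal{R},\qquad(|a|^2)'\leq-|a|^2+\mathcal{R}.
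\]
Therefore $\Phi\coloneqq|\alpha_1|^2-|\alpha_2|^2-|a|^2$ satisfies
\[
\Phi'\geq\tfrac12|x|^2-Ce^{-2\tau/3}.
\]
We have $|\Phi|\leq|x|^2$, which tends to zero by Lemma \ref{lem:small}. Integrating from $\tau$ to $\infty$, we find that $I(\tau)\coloneqq\int_\tau^\infty|x|^2$ is finite and
\[
I\leq-2\Phi+Ce^{-2\tau/3}\leq-2I'+Ce^{-2\tau/3}.
\]
Hence $I\leq Ce^{-\tau/2}$. Finally, $\delta d$ and $\Delta$ are uniformly bounded on our finite dimensional spaces of equivariant tensors, by Proposition \ref{prop:compact}. So $|(|x|^2)'|\leq C|x|^2+Ce^{-2\tau/3}$, and one more integration gives the pointwise bound.
\end{proof}

For $s\neq0$, let $D_s\colon\gg\to\gg$ be the identity on $\kk$ and multiplication by $s$ on $V$.

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $K$ be the subgroup of Proposition \ref{prop:K}. By Lemma \ref{lem:integrable}, $\varepsilon\leq Ce^{-\tau/3}$.

The second equation in \eqref{eq:slow} shows that $|(\log e^{-\tau}c(U,U))'|\leq Ce^{-\tau/3}$ for all nonzero $U\in V$. Thus $e^{-\tau}c$ converges to a positive definite $\Ad(K)$-invariant inner product on $V$, that is, to a $G$-invariant metric $g_B$ on $G/K$. By the first equation in \eqref{eq:slow}, together with \eqref{eq:grad}, Proposition \ref{prop:compact} and Lemma \ref{lem:loj}, $\gamma$ converges to a metric $g_E$ with $\ric(g_E)=\frac12g_E$. This is (2).

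Since $|x|\to0$, we have shown that
\begin{equation}\label{eq:qconv}
q(\tau)\coloneqq D_{e^{-\tau/2}}^*\,\hg(\tau)\longrightarrow g_E\oplus g_B\quad\text{on }\ff\oplus V.
\end{equation}
The blocks of $g(t)$ on $\ff\times\ff$, $\ff\times V$ and $V\times V$ are those of $q$ multiplied by $e^{-\tau}$, $e^{-\tau/2}$ and $1$, respectively. This gives (1).

For (3), let $s=\lambda^{-1/2}$ and $g_\lambda(\sigma)=\lambda g(T+\sigma/\lambda)$. By \eqref{eq:qconv}, $D_s^*g_\lambda(\sigma)\to|\sigma|g_E\oplus g_B$, locally uniformly in $\sigma<0$. Consider the $K$-equivariant maps
\[
\Psi_s\colon F\times V\to M,\qquad\Psi_s(y,U)=\exp(sU)\cdot y .
\]
Since $F$ is compact, $\Psi_1$ is a diffeomorphism from a neighborhood of $F\times\{0\}$ onto a neighborhood of $F$. So $\Psi_s$ embeds any given compact set once $s$ is small. Let $J(U)=\sum_{j\geq0}(-\ad U)^j/(j+1)!$. At the point $(p,U)$, for $X\in\ff$ and $W\in V$,
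\[
d\Psi_s(X,W)=\exp(sU)_*\big(X+sJ(sU)W\big)(p).
\]
Hence the squared length of $(X,W)$ for $\Psi_s^*g_\lambda(\sigma)$ is the squared length, for $D_s^*g_\lambda(\sigma)$, of
\[
X+s\,(J(sU)W)_\ff+(J(sU)W)_V .
\]
As $s\to0$ this vector converges to $X+W$, smoothly for $U$ in compact sets. By $K$-equivariance, $\Psi_s^*g_\lambda(\sigma)$ converges smoothly on compact subsets of $F\times V$ to the product of $|\sigma|g_E$ and the flat metric defined by $g_B$ on $V$.
\end{proof}

\begin{remark}
By (1), $\kk$ consists exactly of the Killing fields in $\gg$ whose $g(t)$-length at $p$ tends to zero. Since $K/H$ is connected, the singular data are uniquely determined by the flow. The proof also gives rates. We have $g(t)-\pi^*g_B=O((T-t)^{1/4})$. Moreover, the inequality $-\mathcal{E}'\geq C^{-1}\mathcal{E}^{2-2\kappa}$ from the proof of Lemma \ref{lem:loj} shows that $\gamma-g_E=O(|\log(T-t)|^{-\beta})$, with $\beta=\kappa/(1-2\kappa)$.
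\end{remark}

\begin{corollary}\label{cor:through}
Every $G$-invariant metric on $G/H$ determines compact subgroups $H=K_0\subset\dots\subset K_m$, with $2m\leq\dim G/H$, times $0=T_0<\dots<T_m<T_{m+1}=\infty$, and $G$-invariant Ricci flows $g_j(t)$ on $G/K_j$, $t\in[T_j,T_{j+1})$, such that $g_0(0)$ is the given metric and the following holds. For $j<m$, as $t\to T_{j+1}$, the spaces $(G/K_j,g_j(t))$ converge in the pointed Gromov--Hausdorff topology to $(G/K_{j+1},g_{j+1}(T_{j+1}))$. The last space $G/K_m$ may be a point.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:A} repeatedly, each time restarting the flow from $g_B$. The dimension drops by at least two at each step. It remains to check the convergence. By \eqref{eq:qconv}, we have $g(t)\geq(1-o(1))\pi^*g_B$. The same limit shows that lifting a curve in $G/K$ to the invariant distribution defined by $V$ multiplies its length by $1+o(1)$. As the fibers have diameter $O(\sqrt{T-t})$, the map $\pi$ is a Gromov--Hausdorff approximation on bounded sets.
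\end{proof}

\section{The set of $G$-invariant metrics with given singular data}\label{sec:set}

Let $\cM$ be the space of $G$-invariant metrics on $G/H$, and let $N=\dim\cM$. Fix a compact subgroup $K\supset H$ with $F=K/H$ connected and of positive dimension, and choose $\ff$ and $V$ as in Notation \ref{not:blocks}. The bracket $\mu_s\coloneqq D_s^{-1}\mu(D_s\cdot,D_s\cdot)$ agrees with $\mu$ on $\kk\times\gg$, and
\[
\mu_s(U,W)=s[U,W]_V+s^2[U,W]_\kk\qquad\text{for }U,W\in V.
\]
It is thus a polynomial in $s$, whose value at $s=0$ is $\mu_0$. In the variables $s=e^{-\tau/2}$ and $q=D_s^*\hg$, equation \eqref{eq:rescaled} becomes
\begin{equation}\label{eq:auto}
q'=q-2\ric_{\mu_s}(q)-\tfrac12\big(q(\pr_V\cdot,\cdot)+q(\cdot,\pr_V\cdot)\big),\qquad s'=-\tfrac12s .
\end{equation}
This is a smooth autonomous system on $\cM\times\RR$. Its trajectories with $s>0$ correspond to Ricci flows through
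\begin{equation}\label{eq:back}
g(t)=s^2D_{1/s}^*\,q,\qquad T-t=s^2 .
\end{equation}
Each point $(g_E\oplus g_B,0)$ with $\ric(g_E)=\frac12g_E$ is an equilibrium. By \eqref{eq:qconv}, a flow with singular data $(K,g_E,g_B)$ converges to it.

We use the invariant manifold theorem in the following form; see \cite[Chapter 5 and Appendix III]{shub}. Through an equilibrium of a smooth vector field there pass local $C^1$ submanifolds $W^{s}$ and $W^{cs}$. They are tangent to the sums of the generalized eigenspaces of the linearization for the eigenvalues with negative, respectively nonpositive, real part. Trajectories starting in $W^s$ converge to the equilibrium, and $W^{cs}$ contains every point whose forward trajectory stays in a certain open neighborhood of the equilibrium.

\begin{proof}[Proof of Theorem \ref{thm:B}]
(1) The linear form $ds$ is a left eigenvector of the linearization of \eqref{eq:auto} at $(g_E\oplus g_B,0)$, with eigenvalue $-\frac12$. It vanishes on the generalized eigenspaces of all other eigenvalues, so it does not vanish on the tangent space of $W^s$. Hence $W^s$ contains a point with $s>0$. By \eqref{eq:back}, the trajectory of this point gives a Ricci flow on an interval ending at $T$. Along it $(T-t)\scal(g(t))\to\frac12\dim F$, so $T$ is its extinction time. Since $q\to g_E\oplus g_B$, its singular data are $(K,g_E,g_B)$.

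(2) Let $\cB_K\subset\cM$ be the set of initial metrics whose singular data consist of the subgroup $K$, an unstable $g_E$, and any $g_B$. Let $\ell\coloneqq\dim V^H-\dim V^K$. We first bound the dimension of $\cB_K$, and then let $K$ vary.

By \eqref{eq:grad} and Proposition \ref{prop:linear}, the linearization of \eqref{eq:auto} at $(g_E\oplus g_B,0)$ acts on the invariant hyperplane $\{s=0\}$ as
\[
(\dot\gamma,\alpha,a,\dot c)\mapsto\big(2\Hess\cW(\dot\gamma),\ \tfrac12\alpha-\delta d\alpha,\ \Delta a,\ 0\big).
\]
We have $\cW(e^u\gamma)=e^{-u}\scal(\gamma)+\frac u2\dim F+\log\vol(\gamma)$. So at $g_E$ the Hessian of $\cW$ is positive in the scaling direction, and this direction is orthogonal for the Hessian to the volume preserving ones. If $g_E$ is unstable, $\Hess\cW$ therefore has at least two positive eigenvalues.

Next, each $\xi\in(V^*)^H$ defines an equivariant function $F\to V^*$. Its differential is a closed equivariant form, and it vanishes only if $\xi\in(V^*)^K$. So the eigenvalue $\frac12$ occurs in the $\alpha$-block with multiplicity at least $\ell$. We conclude that
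\[
\dim W^{cs}\leq(N+1)-(2+\ell)=N-1-\ell .
\]
Countably many of the associated open neighborhoods cover all the equilibria with $g_E$ unstable. If $g_0\in\cB_K$, then its trajectory eventually stays in one of them. So, for some rational $t$, the metric $g(t)$ lies in the image of $W^{cs}\cap\{s>0\}$ under \eqref{eq:back}, for one of countably many manifolds $W^{cs}$. The Ricci flow for time $t$ is a diffeomorphism between open subsets of $\cM$. Hence $\cB_K$ is covered by countably many $C^1$ images of manifolds of dimension at most $N-1-\ell$.

Each $n\in N_G(H)$ defines a $G$-equivariant diffeomorphism $yH\mapsto ynH$. Pulling back by it commutes with the Ricci flow and maps $\cB_K$ onto $\cB_{nKn^{-1}}$. The Lie algebra of $N_G(H)$ is $\hh\oplus\ff^H\oplus V^H$, and that of $N_G(H)\cap N_G(K)$ contains $\hh\oplus\ff^H\oplus V^K$. The quotient of these two groups thus has dimension at most $\ell$. Using countably many local sections over this quotient, we cover $\bigcup_{n\in N_G(H)}\cB_{nKn^{-1}}$ by countably many $C^1$ images of manifolds of dimension at most $N-1$. So this union is a null set.

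It remains to see that the compact subgroups containing $H$ fall into countably many $N_G(H)$-conjugacy classes. A compact Lie group has countably many conjugacy classes of closed subgroups \cite{pal}, and the maximal compact subgroups of $G$ are all conjugate. Hence there are countably many $G$-conjugacy classes of pairs $H'\subset K'$ of compact subgroups of $G$. If two pairs $H\subset K$ and $H\subset K'$ are conjugate, then the conjugating element lies in $N_G(H)$. This completes the proof.
\end{proof}

\begin{thebibliography}{BWZ04}

\bibitem[Ara25]{ara} R. Araujo, \emph{Finite extinction time of a family of homogeneous Ricci flows}, arXiv:2507.05097.

\bibitem[Bes87]{be} A. L. Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem[B\"oh15]{boe} C. B\"ohm, \emph{On the long time behavior of homogeneous Ricci flows}, Comment. Math. Helv. \textbf{90} (2015), 543--571.

\bibitem[BLS19]{bls} C. B\"ohm, R. Lafuente and M. Simon, \emph{Optimal curvature estimates for homogeneous Ricci flows}, Int. Math. Res. Not. (2019), 4431--4468.

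\bibitem[BWZ04]{bwz} C. B\"ohm, M. Wang and W. Ziller, \emph{A variational approach for compact homogeneous Einstein manifolds}, Geom. Funct. Anal. \textbf{14} (2004), 681--733.

\bibitem[Buz14]{buz} M. Buzano, \emph{Ricci flow on homogeneous spaces with two isotropy summands}, Ann. Global Anal. Geom. \textbf{45} (2014), 25--45.

\bibitem[CMZ24]{cmz} P.-Y. Chan, Z. Ma and Y. Zhang, \emph{On Ricci flows with closed and smooth tangent flows}, Calc. Var. Partial Differential Equations (2024).

\bibitem[CM21]{cm} T. H. Colding and W. P. Minicozzi II, \emph{Singularities of Ricci flow and diffeomorphisms}, arXiv:2109.06240.

\bibitem[EMT11]{emt} J. Enders, R. M\"uller and P. M. Topping, \emph{On Type-I singularities in Ricci flow}, Comm. Anal. Geom. \textbf{19} (2011), 905--922.

\bibitem[FL25]{fl} H. Fang and Y. Li, \emph{Strong uniqueness of tangent flows at cylindrical singularities in Ricci flow}, preprint, 2025.

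\bibitem[Ham82]{ham} R. S. Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. \textbf{17} (1982), 255--306.

\bibitem[IJ92]{ij} J. Isenberg and M. Jackson, \emph{Ricci flow of locally homogeneous geometries on closed manifolds}, J. Differential Geom. \textbf{35} (1992), 723--741.

\bibitem[KP26]{kp} A. M. Krishnan and F. Pediconi, \emph{On the long time behavior of ancient homogeneous Ricci flows}, arXiv:2602.15661.

\bibitem[Laf15]{laf} R. Lafuente, \emph{Scalar curvature behavior of homogeneous Ricci flows}, J. Geom. Anal. \textbf{25} (2015), 2313--2322.

\bibitem[Lau13]{lau} J. Lauret, \emph{Ricci flow of homogeneous manifolds}, Math. Z. \textbf{274} (2013), 373--403.

\bibitem[\L oj65]{loj} S. \L ojasiewicz, \emph{Ensembles semi-analytiques}, IH\'ES lecture notes, 1965.

\bibitem[MZ98]{mz} F. Merle and H. Zaag, \emph{Optimal estimates for blowup rate and behavior for nonlinear heat equations}, Comm. Pure Appl. Math. \textbf{51} (1998), 139--196.

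\bibitem[Nab10]{nab} A. Naber, \emph{Noncompact shrinking four solitons with nonnegative curvature}, J. Reine Angew. Math. \textbf{645} (2010), 125--153.

\bibitem[Pal60]{pal} R. S. Palais, \emph{The classification of $G$-spaces}, Mem. Amer. Math. Soc. \textbf{36} (1960).

\bibitem[PS22]{ps} F. Pediconi and S. Sbiti, \emph{Collapsed ancient solutions of the Ricci flow on compact homogeneous spaces}, Proc. Lond. Math. Soc. \textbf{125} (2022), 1130--1151.

\bibitem[PW09]{pw} P. Petersen and W. Wylie, \emph{On gradient Ricci solitons with symmetry}, Proc. Amer. Math. Soc. \textbf{137} (2009), 2085--2092.

\bibitem[Shu87]{shub} M. Shub, \emph{Global stability of dynamical systems}, Springer, 1987.

\end{thebibliography}

\end{document}
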